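\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\fin}{\nolinebreak\hfill$\Box$}

\begin{document}
\title{\bf On threefolds of $\proj_4$ with many nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct in every degree $d\geq 3$ a hypersurface of $\proj_4$ with
$\frac{5}{12}d^4+O(d^3)$ nodes and no other singularity. This improves
Chmutov's constant $\frac{7}{18}$. The same method gives surfaces of $\proj_3$
with only rational double points and total Milnor number
$\frac{7}{12}d^3+O(d^2)$.
\end{abstract}

\tableofcontents

\section*{Introduction}

A node of a complex hypersurface is a singular point where the Hessian of a
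local equation is nondegenerate. A hypersurface is nodal if all its singular
points are nodes. Let $N(d)$ be the largest number of nodes of a nodal
hypersurface of degree $d$ in $\proj_4(\complex)$.

The computation of $N(d)$ is a classical problem. One has $N(3)=10$ and
$N(4)=45$, attained by the Segre cubic and the Burkhardt quartic, and there is a
quintic with $130$ nodes (Cf [vS]). For large $d$, the construction of Chmutov
([Ch], see also [La]) and the spectral bound of Varchenko [V] give
$$\tfrac{7}{18}\,d^4+O(d^3)\;\leq\; N(d)\;\leq\;\tfrac{11}{24}\,d^4+O(d^3).$$
Chmutov's threefold has affine equation $G(x,y)=G(z,w)$, where $G$ is the folding
polynomial of the root system $A_2$. The critical points of $G$ lie on three
levels, asymptotically in the proportions $\frac12,\frac13,\frac16$, and
$\frac7{18}$ is the sum of the squares of these numbers. The variants of $G$ used
by Escudero (Cf [E1], [E2]) change only the terms of lower order. To our
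knowledge the constant $\frac7{18}$, which dates from 1992, is the best
published one. Our main result is:

\begin{description}
\item[Theorem \ref{main}] {\it For every $d\geq 3$,
$$N(d)\;\geq\;\binom d2^2+\frac14\binom{2d-2}{4}\;=\;\frac5{12}\,d^4+O(d^3).$$}
\end{description}

The method also applies to surfaces $S\subset\proj_3$ with only rational double
points. Write $\mu(S)$ for the sum of the Milnor numbers of these points. Hodge
theory bounds it by $\frac23d^3+O(d^2)$. The surfaces of Labs [La] have about
$\frac{3j+2}{6j(j+1)}d^3$ points of type $A_j$, so their total Milnor number
approaches $\frac12d^3$ when $j$ is large. The cyclic cover of degree $d$ of the
plane branched over $d$ general lines also gives the constant $\frac12$, and we
know of no published family with a larger one.

\begin{description}
\item[Theorem \ref{milnor}] {\it For every $d\geq4$ there is a surface
$S\subset\proj_3$ of degree $d$, with only singularities of types $A_1$ and
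$A_{d-1}$, such that
$$\mu(S)\;\geq\;(d-1)\binom d2+\frac12\binom{d-1}3\;=\;\frac7{12}\,d^3+O(d^2).$$}
\end{description}

Both theorems are lower bounds. They fall short of determining the exact
asymptotic constants, and we leave these two problems open. The proposition
\ref{limit} shows that $\frac5{12}$ cannot be improved within the family of
threefolds considered here.

Our hypersurfaces are not in separated variables. We regard $\proj_n$ as the
space of effective divisors $p_1+\dots+p_n$ on the line, and we use the equation
$$\varphi(p_1)\cdots\varphi(p_n)=\lambda,$$
where $\varphi$ is a rational function of degree $d$. Singular points then come
from two sources:
\begin{itemize}
\item[-] The hypersurface belongs to a pencil spanned by two unions of
hyperplanes, so it is singular wherever both unions are.
\item[-] Every $n$-tuple of distinct critical points of $\varphi$, other than
zeros and poles, is a singular point of one member of the pencil. If the critical
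values lie in a small multiplicative group, these tuples are shared among very
few members.
\end{itemize}
The first source is classical: for surfaces it goes back to Rohn (Cf [La]). The
idea of using functions with few critical values is due to Chmutov. The functions
that we need for threefolds come from isogenies of elliptic curves, as in the
construction of Latt\`es maps (Cf [Mi]). Passing from a rational function to the
symmetric products of the line is familiar in complex dynamics since the work of
Ueda (Cf [G-H-K]).

\bigskip
The \S1 describes the pencil and its critical points in any dimension. The
threefolds are treated in the \S2 and the surfaces in the \S3. None of the proofs
uses a computer.

\section*{Notations:}

We work over $\complex$. The space $\proj_n$ is the projective space of binary
forms $P$ of degree $n$, and a form is identified with its divisor of zeros on
$\proj_1$. For each $a\in\proj_1$ we fix a vector $\hat a\in\complex^2$
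representing it, and we put $l_a(P)=P(\hat a)$. The hyperplane $H_a=\{l_a=0\}$
consists of the divisors containing $a$.

The ramification divisor of a rational function $\varphi$ of degree $d$ is
written $R_\varphi$. It has degree $2d-2$. A critical point is called simple if
its multiplicity in $R_\varphi$ is $1$. The group of fourth roots of unity is
written $U_4$.

\section{The pencil associated to a rational function}

\subsection{Its equation}

\begin{lemma}\label{position}
If $a_1,\dots,a_k$ are distinct points in the support of $D\in\proj_n$, then
local equations of $H_{a_1},\dots,H_{a_k}$ are part of a system of coordinates at
$D$.
\end{lemma}

We have $k\leq n$. By Lagrange interpolation, the linear forms
$l_{a_1},\dots,l_{a_k}$ are then independent. \fin

\bigskip
Let $\varphi$ be a rational function of degree $d$, with zeros $a_1,\dots,a_d$
and poles $b_1,\dots,b_d$, repeated according to multiplicity. There is a
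constant $c\neq0$ such that
$$\varphi(p)=c\,\prod_{i=1}^d\frac{\det(\hat a_i,\hat p)}{\det(\hat b_i,\hat p)}.$$
The divisor $D=p_1+\dots+p_n$ corresponds to the form
$P=\prod_j\det(\,\cdot\,,\hat p_j)$. Hence
$$F_\varphi(D):=\prod_{j=1}^n\varphi(p_j)
=c^n\,\frac{l_{a_1}\cdots l_{a_d}}{l_{b_1}\cdots l_{b_d}}(P).$$
For $\lambda\in\complex^*$ we define a hypersurface $X_\lambda\subset\proj_n$ of
degree $d$ by
\begin{equation}\label{pencil}
c^n\,l_{a_1}\cdots l_{a_d}-\lambda\,l_{b_1}\cdots l_{b_d}=0.
\end{equation}
Let $\Omega$ be the complement of all the $H_{a_i}$ and $H_{b_i}$. The function
$F_\varphi$ is a unit on $\Omega$, and $X_\lambda\cap\Omega$ is its fiber over
$\lambda$. By (\ref{pencil}), a point of $X_\lambda\setminus\Omega$ lies on at
least one $H_{a_i}$ and on at least one $H_{b_i}$.

\subsection{Its critical points}

\begin{proposition}\label{critical}
A divisor $D\in\Omega$ is a critical point of $F_\varphi$ if and only if
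$D\leq R_\varphi$. If such a $D$ is reduced, it is a nondegenerate critical point
if and only if all its points are simple critical points of $\varphi$.
\end{proposition}

Write $D=\sum_j n_jp_j$ with distinct $p_j$. Choose disjoint small discs around
the $p_j$, with coordinates $u_j$ centered at $p_j$. A divisor close to $D$ has
$n_j$ points in the $j$-th disc. Let $s_{j,k}$ be the sum of the $k$-th powers of
their coordinates. By Newton's formulas, the $s_{j,k}$ with $1\leq k\leq n_j$
form a system of coordinates of $\proj_n$ at $D$. For $k>n_j$, the function
$s_{j,k}$ is a weighted homogeneous polynomial of weight $k$ in
$s_{j,1},\dots,s_{j,n_j}$, so it has no linear term.

As $p_j$ is neither a zero nor a pole of $\varphi$, we can expand a branch of the
logarithm on the $j$-th disc as $\log\varphi=\sum_{k\geq0}c_{j,k}u_j^k$. This
gives, near $D$,
$$\log F_\varphi=\mbox{constant}+\sum_j\sum_{k\geq1}c_{j,k}\,s_{j,k}.$$
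The differential at $D$ is therefore
$\sum_j\sum_{k=1}^{n_j}c_{j,k}\,ds_{j,k}$. It is zero exactly when $d\varphi$
vanishes to order at least $n_j$ at each $p_j$, that is, when $D\leq R_\varphi$.

If all the $n_j$ are $1$, then $s_{j,k}=u_j^k$, and the Hessian of
$\log F_\varphi$ at $D$ is diagonal with entries $2c_{j,2}$. When $c_{j,1}=0$,
the condition $c_{j,2}\neq0$ means that $p_j$ is a simple critical point. \fin

\section{Nodal threefolds}

In this section $n=4$ and $d\geq3$.

\subsection{The singular points of $X_\lambda$}

\begin{proposition}\label{nodes}
Assume that the zeros, the poles and the critical points of $\varphi$ are all
simple. Let $\nu(\lambda)$ be the number of sets $\{p_1,\dots,p_4\}$ of four
distinct critical points with $\varphi(p_1)\cdots\varphi(p_4)=\lambda$. Then, for
every $\lambda\in\complex^*$, the hypersurface $X_\lambda$ is irreducible and
nodal, and it has exactly $\binom d2^2+\nu(\lambda)$ nodes.
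\end{proposition}

a) Let $D\in X_\lambda\setminus\Omega$. Its support contains $k\geq1$ zeros and
$m\geq1$ poles of $\varphi$, with $k+m\leq4$. By the lemma \ref{position}, there
are local coordinates at $D$ in which (\ref{pencil}) reads
$$x_1\cdots x_k-u\,y_1\cdots y_m=0,$$
where $u$ is a unit. If $k=1$ or $m=1$, this equation has a nonzero linear part,
so $D$ is a smooth point. Otherwise $k=m=2$. The quadratic part is then
$x_1x_2-u(D)y_1y_2$, which has rank $4$, so $D$ is a node. This last case occurs
exactly for the $\binom d2^2$ divisors made of two distinct zeros and two
distinct poles, all of which lie on $X_\lambda$.

\smallskip
b) The singular points of $X_\lambda\cap\Omega$ are the critical points of
$F_\varphi$ with value $\lambda$. By hypothesis, $R_\varphi$ is reduced and
contains no zero and no pole of $\varphi$. So, by the proposition
\ref{critical}, the critical points of $F_\varphi$ on $\Omega$ are the sets of
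four distinct points of $R_\varphi$, and they are all nondegenerate. This gives
$\nu(\lambda)$ more nodes.

\smallskip
The singular locus of $X_\lambda$ is thus finite. A reducible or nonreduced
hypersurface of $\proj_4$ is singular at least along a surface, so $X_\lambda$ is
reduced and irreducible. \fin

\subsection{Rational functions with critical values in $U_4$}

\begin{lemma}\label{isogeny}
There is a rational function $\varphi$ of degree $d$ whose critical points are
all simple and whose critical values lie in $U_4$. When $d$ is odd, we can also
require that there be $\frac{d-1}2$ critical points over each element of $U_4$.
\end{lemma}

Let $x:E\rightarrow\proj_1$ be the double cover branched over $U_4$. Take one of
its ramification points as origin of the elliptic curve $E$. Then $x$ is the
quotient by $\pm1$, and it maps the group $E[2]$ of $2$-torsion points
bijectively onto $U_4$.

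Write $E=\complex/\Lambda$ and choose a sublattice $\Lambda'\subset\Lambda$ of
index $d$. Let $\pi:E'=\complex/\Lambda'\rightarrow E$ be the corresponding
isogeny, and let $x':E'\rightarrow\proj_1$ be the quotient by $\pm1$. The
function $x\circ\pi$ is even of degree $2d$, so $x\circ\pi=\varphi\circ x'$ for a
rational function $\varphi$ of degree $d$. Since $\pi$ is unramified, the
ramification indices at any $q\in E'$ satisfy
$$e_\varphi(x'(q))\cdot e_{x'}(q)=e_x(\pi(q)).$$
It follows that $e_\varphi(x'(q))=2$ if $\pi(q)\in E[2]$ and $q\notin E'[2]$, and
that $e_\varphi(x'(q))=1$ otherwise. This proves the first assertion.

When $d$ is odd, $\pi$ induces a bijection from $E'[2]$ to $E[2]$. Each point of
$E[2]$ then has $d-1$ preimages outside $E'[2]$, and $x'$ identifies them in
pairs. \fin

\subsection{The number of nodes}

\begin{theorem}\label{main}
For every $d\geq3$ there is an irreducible nodal hypersurface of degree $d$ in
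$\proj_4$ with at least
$$\binom d2^2+\frac14\binom{2d-2}4=\frac5{12}\,d^4+O(d^3)$$
nodes. When $d$ is odd, there is one with exactly
$$\binom d2^2+\frac14\binom{2d-2}4+\frac14\binom d2$$
nodes.
\end{theorem}

Take $\varphi$ as in the lemma \ref{isogeny}. Neither $0$ nor $\infty$ is a
critical value, so the zeros and the poles of $\varphi$ are simple, and the
proposition \ref{nodes} applies. There are $2d-2$ critical points, and a product
of four critical values lies in the group $U_4$. Hence
$$\sum_{\lambda\in U_4}\nu(\lambda)=\binom{2d-2}4,$$
and one of the four terms is at least a quarter of the sum. The coefficient of
$d^4$ in the resulting bound is $\frac14+\frac14\cdot\frac{16}{24}=\frac5{12}$.

Now let $d=2m+1$, so that there are $m$ critical points over each element of
$U_4$. By orthogonality of the characters of $U_4$, the number $\nu(\lambda)$ is,
for $\lambda\in U_4$, the coefficient of $t^4$ in
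$$\frac14\sum_{j=0}^3\lambda^{-j}\prod_{\zeta\in U_4}(1+\zeta^jt)^m.$$
The product is $(1+t)^{4m}$ for $j=0$, it is $(1-t^2)^{2m}$ for $j=2$, and it is
$(1-t^4)^m$ for $j=1$ and $j=3$. Taking $\lambda=-1$, we find
$$4\,\nu(-1)=\binom{4m}4+\binom{2m}2+2m=\binom{2d-2}4+\binom d2,$$
which is the second assertion. \fin

\begin{example}\rm
For $d=3$ the theorem gives the maximal number $10$. For $d=5$ it gives $120$
nodes, fewer than in [vS]. The next table compares it with the threefolds
$G(x,y)=G(z,w)$ of the introduction, using the distribution of the critical
points of $G$ given in [Ch] and [La].
\begin{center}
\begin{tabular}{l|ccccc}
$d$ & 7 & 8 & 9 & 10 & 11\\ \hline
Chmutov & 566 & 1029 & 1720 & 2745 & 4150\\
Theorem \ref{main} & 570 & $\geq1035$ & 1760 & $\geq2790$ & 4250
\end{tabular}
\end{center}
\end{example}

\subsection{A bound for this family}

\begin{proposition}\label{limit}
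For any rational function $\varphi$ of degree $d$ and any
$\lambda\in\complex^*$, the number of nodes of $X_\lambda$ is at most
$$\binom d2^2+\frac d8\binom{2d-2}3+(2d-2)^3=\frac5{12}\,d^4+O(d^3).$$
\end{proposition}

At a point $D\in X_\lambda\setminus\Omega$, the local equation is
$$x_1^{\alpha_1}\cdots x_k^{\alpha_k}-u\,y_1^{\beta_1}\cdots y_m^{\beta_m}=0,$$
where $k,m\geq 1$, $k+m\leq4$, and the exponents are the multiplicities of the
zeros and poles contained in $D$. If $D$ is a node, both monomials have degree at
least $2$ and the quadratic part has rank $4$. This forces $k=m=2$, so there are
at most $\binom d2^2$ such nodes.

By the proposition \ref{critical}, the other nodes are divisors
$D\leq R_\varphi$. The nonreduced ones have the form $2p+q+r$, so there are at
most $(2d-2)^3$ of them. For a reduced one, any three of its points determine the
value of $\varphi$ at the fourth. A fiber of $\varphi$ contains at most $d/2$
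critical points, and each such divisor contains four triples. There are therefore
at most $\frac14\cdot\frac d2\binom{2d-2}3$ reduced ones. \fin

\section{Surfaces with rational double points}

In this section $n=3$ and $d\geq4$.

\subsection{The total Milnor number}

Let $T_d$ be the Chebyshev polynomial, defined by $T_d(\cos\theta)=\cos d\theta$.
It has $d$ simple zeros and a pole of order $d$ at $\infty$. Its finite critical
points are the $\cos(k\pi/d)$ with $1\leq k\leq d-1$. They are simple, with
critical values $(-1)^k$.

\begin{theorem}\label{milnor}
Take $\varphi=T_d$. For one of the two values $\lambda=\pm1$, the surface
$S=X_\lambda\subset\proj_3$ has $\binom d2$ singular points of type $A_{d-1}$, at
least $\frac12\binom{d-1}3$ nodes, and no other singularity. In particular
$$\mu(S)\geq(d-1)\binom d2+\frac12\binom{d-1}3=\frac7{12}\,d^3+O(d^2).$$
\end{theorem}

A divisor $D\in X_\lambda\setminus\Omega$ contains $\infty$ and either one or two
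distinct zeros of $T_d$. By the lemma \ref{position}, the local equation at $D$
is $x_1=u\,y^d$ in the first case and $x_1x_2=u\,y^d$ in the second, where $u$ is
a unit. After absorbing a $d$-th root of $u$ in $y$, we see that $D$ is smooth in
the first case and of type $A_{d-1}$ in the second. There are $\binom d2$
divisors of the second kind.

By the proposition \ref{critical}, the critical points of $F_\varphi$ on $\Omega$
are the $\binom{d-1}3$ sets of three distinct finite critical points of $T_d$.
They are nondegenerate, and their values are $\pm1$. At least half of them have
the same value, which we take as $\lambda$. \fin

\subsection{An application to Picard numbers}

Let $S\subset\proj_3$ be a surface of degree $d$ with only rational double
points, and let $\widetilde S$ be its minimal resolution. By simultaneous
resolution, $\widetilde S$ has the Hodge numbers of a smooth surface of degree
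$d$. The hyperplane class and the $\mu(S)$ exceptional curves are independent in
the N\'eron--Severi group, so
$$\mu(S)+1\;\leq\;\rho(\widetilde S)\;\leq\;h^{1,1}(\widetilde S)
=\frac{d(2d^2-6d+7)}3.$$
Together with the theorem \ref{milnor}, this gives:

\begin{corollary}
There are surfaces $S_d\subset\proj_3$ of every degree $d\geq4$, with only
rational double points, such that
$$\liminf_{d\rightarrow\infty}\;
\frac{\rho(\widetilde S_d)}{h^{1,1}(\widetilde S_d)}\;\geq\;\frac78.$$
\end{corollary}

For $d=4$, $5$ and $6$, the best choice of $\lambda$ gives $1$, $2$ and $6$
nodes. The total Milnor numbers are then $19$, $42$ and $81$, while the upper
bounds $h^{1,1}-1$ are $19$, $44$ and $85$.

\end{document}
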